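# Minimal relations between solutions of a differential equation occur in every length but one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Freitag, Jaoui and Moosa proved that if any three distinct nonalgebraic solutions of an algebraic differential equation of order greater than one are generic and independent, then any number are. We remove the hypothesis that there are no relations between pairs of solutions, and we replace three by an arbitrary number. For any system of ordinary algebraic differential equations, if there is a minimal relation among $m$ solutions for one $m\ge3$, then there is one for every $m\ge 3$, with at most one exception. An exception forces a Riccati factor on a variety from an explicit list, and every variety in the list occurs. In particular, for every system, if any four pairwise independent solutions are independent, then so are any number.

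## 1. Introduction

Let $(k,\delta)$ be an ordinary differential field of characteristic zero. We assume that $k$ is algebraically closed, which does not affect questions of algebraic independence. Solutions are taken in a saturated differentially closed field $\mathcal U\supset k$, with constants $\mathcal C$.

For a finite tuple $a$, let $k\langle a\rangle$ be the differential field it generates, and let $\dim a=\operatorname{trdeg}(k\langle a\rangle/k)$. Tuples $a_1,\dots,a_m$ are *independent* if the fields $k\langle a_i\rangle$ are algebraically independent over $k$.

### Known results

Consider an irreducible equation $P(y,\delta y,\dots,\delta^ny)=0$ of order $n$. Condition $(C_m)$ says that every nonalgebraic solution has dimension $n$ and that any $m$ distinct ones are independent.

Freitag, Jaoui and Moosa [FJM1] proved that all the $(C_m)$ follow from $(C_3)$ if $n>1$, from $(C_4)$ if $n=1$, and from $(C_2)$ if $\delta=0$ on $k$. They proved the same for complete types. These numbers are optimal.

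Later work has gone in three directions.

* The degree of nonminimality of a finite rank type is at most two [FJM2].
* If some power of an algebraic vector field has a nonconstant rational first integral, then so does its square [JM]. For nonautonomous equations of order $n$, the optimal power is $n+3$ [FM, FLLN].
* There are analogues of [FJM1] for difference equations [Fr, KM].

The theorem of [FJM1] gives no information once there is a single relation between two distinct solutions, for instance a symmetry $y\mapsto -y$. One should then ask about relations among *pairwise independent* solutions. For minimal types this is governed by the Zilber trichotomy. To my knowledge, no bound was known for general equations.

### New results

A *circuit of length $m$* is a dependent family $a_1,\dots,a_m$ all of whose proper subfamilies are independent. Every dependent family contains a circuit.

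Let $Y$ be the solution set of any system of algebraic differential equations and inequations over $k$, in any finite number of unknowns. More generally, $Y$ may be any set of finite tuples invariant under $\operatorname{Aut}(\mathcal U/k)$. We do not assume irreducibility or finite dimension. Put
$$\Sigma(Y)=\{m\ge 3:\ \text{there is a circuit of length $m$ consisting of elements of }Y\}.$$
We call this set *full* if it equals $\{3,4,5,\dots\}$.

The exceptions come from the following varieties. Here $\mathbb S_l$ is one of the two families of maximal isotropic subspaces of a $2l$-dimensional quadratic space.

| $d$ | variety $X$ listed for $d$ | $\dim X$ |
|---|---|---|
| any $d\ge3$ | Grassmannian $\operatorname{Gr}(r,(d-1)r)$, $r\ge1$ | $(d-2)r^2$ |
| $4$ | Cayley plane $E_6/P_1$ | $16$ |
| $3$ | smooth quadric $Q^n$, $n\ge3$ | $n$ |
| $3$ | Lagrangian Grassmannian $\operatorname{LG}(r,2r)$, $r\ge3$ | $r(r+1)/2$ |
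| $3$ | spinor variety $\mathbb S_{2r}$, $r\ge3$ | $r(2r-1)$ |
| $3$ | $E_7/P_7$ | $27$ |

These are the projective spaces of dimension $d-2$ over matrix algebras, the projective plane over the octonions, and the projective lines over simple Jordan algebras.

We say that $a$ has a *Riccati factor on $X$* if $k\langle a\rangle$ contains a tuple whose type is modelled on a transitive action of a simple algebraic group on $X$. This means that the differential Galois action on the conjugates of the tuple is that action; see Definition 2.1. The basic example is a matrix Riccati equation with full Galois group, for which $X$ is a Grassmannian.

**Theorem 1.** *Exactly one of the following holds.*

* **(a)** *$\Sigma(Y)=\emptyset$. In this case no element of $Y$ belongs to a circuit of length at least $3$, even if the other members are arbitrary tuples.*
* **(b)** *$\Sigma(Y)$ is full.*
* **(c)** *$\Sigma(Y)$ omits exactly one integer $d\ge3$. In this case every $a\in Y$ that belongs to a circuit of length at least $3$ satisfies $d-2\le\dim a<\infty$ and has a Riccati factor on a variety listed for $d$.*

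*Case (c) is impossible if $\delta=0$ on $k$. Over $\mathbb C(z)^{\rm alg}$, every entry $(d,X)$ of the table occurs, for a first order system in $\dim X$ unknowns.*

A family is *$h$-wise independent* if all its subfamilies of at most $h$ members are independent.

**Corollary 2.** *Let $h\ge2$. If some $h$-wise independent family in $Y$ is dependent, then there is such a family with $h+2$ members. This is optimal for every $h$. Except in case (c) with $d=h+1$, there is such a family with $h+1$ members.*

*In particular, if any four pairwise independent solutions are independent, then any number of pairwise independent solutions are independent.*

As in [FJM1], the short family need not be a subfamily of the given one.

The next corollary concerns the setting of [FJM1].

**Corollary 3.** *Suppose that all elements of $Y$ have dimension $n\geq 1$, and that any two distinct ones are independent. Suppose that for a single $d\ge3$ there is no circuit of length $d$ in $Y$. Then any number of distinct elements of $Y$ are independent, unless $d=n+2$ and the type of some element of $Y$ is modelled on $(\operatorname{PGL}_{n+1},\mathbb P^n)$.*

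The case $d=3$ gives Theorems A(a) and C(a) of [FJM1]. Their hypothesis $n>1$ is the condition $3\neq n+2$.

In the autonomous case, two solutions determine $\Sigma$. For a type $p$ we write $\Sigma(p)=\Sigma(p(\mathcal U))$.

**Theorem 4.** *Suppose $\delta=0$ on $k$. Let $a_1,a_2$ be independent realisations of a finite-dimensional type $p$ over $k$. Then $\Sigma(p)$ is empty if $k\langle a_1,a_2\rangle$ has no new constants, and full otherwise.*

*Consequently, let $\gamma_1,\dots,\gamma_m$, with $m\ge2$, be holomorphic integral curves, defined on a common disc, of an algebraic vector field on an irreducible complex variety $V$. If $(\gamma_i,\gamma_j)$ has Zariski dense image in $V^2$ for all $i\ne j$, then $(\gamma_1,\dots,\gamma_m)$ has Zariski dense image in $V^m$.*

Section 3 reduces Theorem 1 to a statement about algebraic homogeneous spaces, which is proved in Section 4. Section 5 completes the proofs, and Section 6 constructs the examples.

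Several ideas are borrowed. The use of binding groups and collinearity comes from [FJM1]. The passage to primitive actions and to Popov's classification follows [FM]. Extracting a nontrivial regular type from a circuit is a classical argument; compare [BH, Go].

## 2. Tools

We use standard stability theory in $\mathrm{DCF}_0$, as in [Pi1]. Independence as defined above is forking independence over $k$. Types over $k$ are stationary, and $\operatorname{dcl}(ka)=k\langle a\rangle$. A *factor* of $\operatorname{tp}(a/k)$ is a nonalgebraic type $\operatorname{tp}(b/k)$ with $b$ in $k\langle a\rangle$.

Fix a differential closure $\hat k\subset\mathcal U$ of $k$. Its field of constants is the algebraically closed field $C=k\cap\mathcal C$. Let $\Gamma$ be the group of automorphisms of $\mathcal U$ fixing $k\cup\mathcal C$ pointwise.

By a *homogeneous space* $(G,X)$ we mean a connected algebraic group acting transitively on a variety of positive dimension, all defined over $C$.

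**Definition 2.1.** A type $q$ over $k$ is *modelled on* $(G,X)$ if there is a $\hat k$-definable bijection $\alpha:q(\mathcal U)\to X(\mathcal C)$ under which the permutations induced by $\Gamma$ are exactly those induced by $G(\mathcal C)$.

We use the following known facts.

**(F1) Regular decomposition** [Pi1, §§1.4, 2.5]. Let $M$ be an $\aleph_1$-saturated model. Call two tuples *equidominant* if they are independent over $M$ from exactly the same sets. Every finite tuple is equidominant with a finite $M$-independent family of realisations of regular types over $M$. If the tuple has finite rank, these types can be taken minimal. If $\rho,\rho'\in S(M)$ are nonorthogonal regular types, every realisation of $\rho'$ is equidominant with a realisation of $\rho$.

In particular, a type is nonorthogonal to only finitely many minimal types, up to nonorthogonality.

**(F2) Trichotomy** (Hrushovski–Sokolović; see [Pi2]). Let $A$ be a simple abelian variety not isogenous to one over $\mathcal C$. Its *Manin kernel* $A^\sharp$ is the Kolchin closure of its torsion. It is a locally modular strongly minimal group. Two Manin kernels are nonorthogonal if and only if the abelian varieties are isogenous. Every nontrivial minimal type is nonorthogonal to $\mathcal C$ or to a Manin kernel.

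**(F3) Binding groups** [Pi1, §7.4]. Let $D$ be a $k$-definable strongly minimal set. A type over $k$ that is nonorthogonal to $D$ has a $D$-internal factor.

Suppose $q$ is nonalgebraic, $D$-internal and *weakly orthogonal to $D$*, meaning that its realisations are independent from all tuples from $D$. Then $q(\mathcal U)$ is $k$-definable. Its binding group is a $k$-definable group acting $k$-definably, faithfully and transitively on it. This group is definably isomorphic, over parameters, to a group interpretable in $D$.

If $D=\mathcal C$, then $q$ is modelled on a homogeneous space; see [FJM2, §2].

**(F4) Imaginaries** [Ma, §8.2]. If $D$ is strongly minimal and $k$-definable, with $D(k)$ infinite, then every element of $\operatorname{dcl}(kD)$ is interalgebraic over $k$ with a tuple from $D$.

**(F5) Groups.** A connected group interpretable in a locally modular strongly minimal set is commutative [Pi1, Ch. 4]. A connected definable group in $\mathrm{DCF}_0$ embeds in an algebraic group [Pi3]. If it is commutative, it therefore has finite $j$-torsion for each $j\ge1$.

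**(F6) Autonomous types.** Suppose $\delta=0$ on $k$.

1. A linear binding group of a $\mathcal C$-internal, weakly $\mathcal C$-orthogonal type over $k$ is commutative ([JM, Fact 6.1]; also [FJM1, proof of Theorem 3.9]).
2. If a finite-dimensional type $p$ is nonorthogonal to $\mathcal C$, then the type of two independent realisations of $p$ is not weakly orthogonal to $\mathcal C$ [JM, Theorem 1.1].

## 3. Reduction to homogeneous spaces

**Lemma 3.1.** *If $b\in\operatorname{acl}(ka)$, then $\Sigma(\operatorname{tp}(b/k))\subseteq\Sigma(\operatorname{tp}(a/k))$.*

*Proof.* Let $b_1,\dots,b_m$ be a circuit of realisations of $\operatorname{tp}(b/k)$. Choose the $a_i$ successively so that $\operatorname{tp}(a_ib_i/k)=\operatorname{tp}(ab/k)$ and $a_i$ is independent from $b_1,\dots,b_m,a_1,\dots,a_{i-1}$ over $kb_i$. The family $(a_i)$ is dependent, because $b_i\in\operatorname{acl}(ka_i)$.

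Let $I$ be a proper set of indices. Start with the independent family $(b_i)_{i\in I}$, and replace $b_i$ by $a_ib_i$ in increasing order of $i$. By transitivity, each step preserves independence. So $(a_i)_{i\in I}$ is independent. ∎

Consider the following condition on a type $p$ over $k$:

$(\dagger)$ *$p$ is infinite-dimensional, or is nonorthogonal to $\mathcal C$, or is nonorthogonal to the Manin kernel of an abelian variety defined over $k$.*

**Proposition 3.2.** *If $a_1,\dots,a_m$ is a circuit of arbitrary finite tuples and $m\ge3$, then $p=\operatorname{tp}(a_1/k)$ satisfies $(\dagger)$.*

*Proof.* We may assume that $p$ is finite-dimensional. Choose an $\aleph_1$-saturated model $M\supset k$ independent from $a_1,\dots,a_m$ over $k$. The family is still a circuit over $M$.

Replacing a member of a family by an equidominant tuple does not change which subfamilies are $M$-independent. By (F1), replace each $a_i$ by an independent block $B_i$ of realisations of regular types, with those in $B_1$ minimal.

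The concatenation of all the blocks is dependent, and it becomes independent if any block is omitted. So a minimal dependent subfamily $J$ of the concatenation meets every block. In particular $|J|\ge3$.

Any two members $x,y$ of $J$ have nonorthogonal types. Indeed, each is independent from $J\setminus\{x,y\}$ over $M$, and they are dependent over $M\cup (J\setminus\{x,y\})$.

Choose $x\in J\cap B_1$ and put $\rho=\operatorname{tp}(x/M)$. By (F1), we can replace every member of $J$ by an equidominant realisation of $\rho$. This gives a circuit over $M$ of length at least $3$, so the minimal type $\rho$ is nontrivial. Since $x$ depends on $a_1$ over $M$, the type $p$ is nonorthogonal to $\rho$. By (F2), $p$ is nonorthogonal to $\mathcal C$ or to a Manin kernel $A_c^\sharp$, where $A_c$ is defined over a field $k(c)$.

In the second case it remains to descend to $k$. The type $p$ is nonorthogonal to every $k$-conjugate of $A_c^\sharp$. Apply the last assertion of (F1), and then (F2), to an infinite independent sequence of conjugates of $c$. We find a conjugate $c'$ independent from $c$ such that $A_c$ and $A_{c'}$ are isogenous.

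This is witnessed by a formula $\varphi(c,c')$ over $k$ in the language of fields. Here $\varphi(c,y)$ says that $A_y$ is an algebraic group and that there is an isogeny $A_c\to A_y$ given by equations of a fixed shape. Since $k$ is algebraically closed, the field type of $c'$ over $k(c)$ is finitely satisfiable in $k$. So $\varphi(c,c_0)$ holds for some $c_0$ in $k$. By (F2), $p$ is nonorthogonal to $A_{c_0}^\sharp$. ∎

**Proposition 3.3.** *Suppose $p=\operatorname{tp}(a/k)$ satisfies $(\dagger)$. Then either $\Sigma(p)$ is full, or $p$ is finite-dimensional and has a factor modelled on a homogeneous space.*

*Proof.* In an infinite connected $k$-definable commutative group, $m-1$ independent generic elements together with their sum form a circuit of generic elements. By Lemma 3.1, $\Sigma(p)$ is therefore full whenever $\operatorname{acl}(ka)$ contains a generic element of such a group.

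If $p$ is infinite-dimensional, some coordinate of $a$ is differentially transcendental, hence generic in $(\mathcal U,+)$. So assume that $p$ is finite-dimensional and nonorthogonal to $D$, where $D$ is $(\mathcal C,+)$ or a Manin kernel over $k$. In both cases $D(k)$ is infinite. By (F3), $p$ has a $D$-internal factor $q=\operatorname{tp}(b/k)$.

Suppose $b$ depends on a tuple $\bar g$ from $D$. The canonical base of $\operatorname{stp}(\bar g/kb)$ lies in $\operatorname{acl}(kb)\cap\operatorname{dcl}(kD)$ and not in $k$. By (F4), $\operatorname{acl}(kb)$ contains a generic element of $D$, so $\Sigma(p)$ is full.

We may thus assume that $q$ is weakly orthogonal to $D$. If $D=\mathcal C$, we are done by (F3).

Let $D$ be a Manin kernel, and let $H$ be the connected component of the binding group of $q$. It has finitely many orbits on $q(\mathcal U)$, hence only one, because $q$ is stationary. By (F5), $H$ is commutative, so $q(\mathcal U)$ is an $H$-torsor.

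Given $m\ge3$, take independent realisations $b_1,\dots,b_{m-1}$ of $q$, and define $b_m\in q(\mathcal U)$ by
$$\sum_{i=2}^m(b_i-b_1)=0. \tag{1}$$
For $i\ge2$, this equation determines $b_i$ from the other members. It determines $b_1$ up to the $(m-1)$-torsion of $H$, which is finite by (F5). So any $m-1$ of the $b_i$ have the same dimension as the whole family, namely $(m-1)\dim q$. The family is therefore a circuit. Thus $\Sigma(q)$ is full, and so is $\Sigma(p)$. ∎

An *$m$-circuit* of a homogeneous space $(G,X)$ is an irreducible closed $G$-invariant subvariety $Z\subsetneq X^m$ over $C$ whose $m$ coordinate projections to $X^{m-1}$ are all dominant. Let $\Sigma(G,X)$ be the set of $m\ge3$ for which an $m$-circuit exists.

**Lemma 3.4.** *Let $q$ be modelled on $(G,X)$.*

1. *We have $\dim q=\dim X$ and $\Sigma(q)=\Sigma(G,X)$.*
2. *If $X\to X'$ is an equivariant surjection over $C$ and $\dim X'>0$, then $q$ has a factor modelled on $(G,X')$.*
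3. *If any two distinct realisations of $q$ are independent, then $G$ is $2$-transitive on $X$.*

*Proof.* As in [FJM2], every $\hat k$-definable $\Gamma$-invariant set is $k$-definable. Indeed, its code $w\in\hat k$ is fixed by $\Gamma$, so $w=f(c)$ for a $k$-definable function $f$ and a tuple $c$ from $\mathcal C$. Since $\hat k\prec\mathcal U$, we can take $c$ in $C$. Hence $w\in k$.

It follows that $\alpha$ matches the $k$-definable subsets of $q(\mathcal U)^m$ with the $G$-invariant constructible subsets of $X^m$ over $C$. In particular, the fibres of $X\to X'$ give a $k$-definable equivalence relation on $q(\mathcal U)$. Elimination of imaginaries then gives (2).

For $\bar b\in q(\mathcal U)^m$, let $Z(\bar b)$ be the smallest invariant closed subset of $X^m$ over $C$ containing $\alpha(\bar b)$. It has the following properties.

* It is irreducible, because $G$ is connected.
* Every irreducible invariant closed set over $C$ arises in this way, from a generic point.
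* The set attached to a subtuple is the closure of the corresponding projection of $Z(\bar b)$.
* $Z(\bar b)$ and $\operatorname{tp}(\bar b/k)$ determine each other, because invariant constructible sets are Boolean combinations of invariant closed sets.

The fields $\hat k$ and $\mathcal C$ are linearly disjoint over $C$, so
$$\operatorname{trdeg}(\hat k\langle\bar b\rangle/\hat k)=\operatorname{trdeg}(C(\alpha(\bar b))/C).$$
Maximising both sides for $m=1$ gives $\dim q=\dim X$. For general $m$, the formula shows that $\bar b$ is independent if $\alpha(\bar b)$ is generic in $X^m$. All independent $m$-tuples of realisations have the same type. Therefore
$$\bar b\text{ is independent}\iff Z(\bar b)=X^m.$$
So $\bar b$ is a circuit exactly when $Z(\bar b)$ is an $m$-circuit. This proves (1).

Under the hypothesis of (3), the displayed equivalence shows that every pair of distinct points of $X(C)$ has a dense orbit in $X^2$. There is at most one dense orbit. ∎

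## 4. Circuits in homogeneous spaces

In this section we work over $C$. Let $t$ be the largest integer such that $G$ has an open orbit on $X^t$. Then $t\ge1$ and $t\dim X\le\dim G$. For $m\le t$, let $O_m$ be the open orbit on $X^m$.

For $3\le m\le t+1$, call a point of $X^m$ *admissible* if all its subtuples of length $m-1$ lie in $O_{m-1}$. The admissible points form a nonempty open set.

**Lemma 4.1.** *Let $m\ge3$.*

1. *If $m>t$, then $m\in\Sigma(G,X)$.*
2. *If $m\le t+1$, then $m\in\Sigma(G,X)$ if and only if some admissible point has an orbit that is not dense.*

*Proof.* (1) By Rosenlicht's theorem, there is a nonconstant invariant rational function on $X^m$. Permuting the variables and taking a general linear combination, we get an invariant function $f$ that depends on each of the $m$ variables.

Choose a point $\bar x$ at which $f$ is regular and all $m$ partial differentials are nonzero. Let $Z$ be the closure of the component through $\bar x$ of the level set of $f$. It is invariant, since $G$ is connected. It is smooth at $\bar x$, with tangent space $\ker df$. This tangent space maps onto the tangent space of $X^{m-1}$ under each projection. So $Z$ is an $m$-circuit.

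(2) The orbit closure of an admissible point dominates each $X^{m-1}$, so it is a circuit if it is proper. Conversely, a general point of a circuit is admissible, and its orbit lies in the circuit. ∎

**Lemma 4.2.** *Every homogeneous space $(G,X)$ has an equivariant quotient $X'$ of positive dimension with one of the following properties:*

* *$\Sigma(G,X')$ is full;*
* *$G$ acts on $X'$ through a simple group, and the stabilisers are maximal parabolic subgroups.*

*Proof.* Among the proper closed subgroups containing a given point stabiliser, choose $H$ of maximal dimension. Put $X'=G/H$, and replace $G$ by its quotient acting faithfully.

Every nontrivial connected closed normal subgroup $A$ is transitive on $X'$. Otherwise $\dim AH=\dim H$, so $A\subseteq H$ and $A$ acts trivially.

Suppose some such $A$ is commutative. Then $X'$ is an $A$-torsor on which $G$ acts by affine maps. Equation (1) defines an invariant subvariety of $X'^m$ isomorphic to $X'^{m-1}$. All its projections to $X'^{m-1}$ have finite fibres, so they are dominant. Hence $\Sigma(G,X')$ is full.

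Suppose there is no such commutative $A$. Then the centre of $G$ is finite, so $G$ is linear. The radical of $G$ is trivial, so $G$ is semisimple.

Assume first that $H^\circ$ is reductive, possibly trivial. Then $G/H$ is affine and has nonconstant regular functions. So some nontrivial irreducible $G$-module $V$ has a nonzero $H$-fixed vector $v$. By complete reducibility for $H$, there is also a nonzero $H$-fixed $\lambda\in V^*$. The function $gH\mapsto\lambda(gv)$ is $H$-invariant. It is nonconstant, since the vectors $gv-v$ span $V$. Thus $H$ has no dense orbit on $X'$, and $t=1$ for $X'$. By Lemma 4.1, $\Sigma(G,X')$ is full.

If $H^\circ$ is not reductive, the Borel–Tits theorem [Hu, §30.3] places $H$ in a proper parabolic subgroup. Parabolic subgroups are connected, so by the choice of $H$ it is itself a maximal parabolic subgroup. It contains all simple factors of $G$ but one. By faithfulness, $G$ is simple. ∎

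**Proposition 4.3.** *Let $G$ be simple and $X=G/P$, with $P$ maximal parabolic. Then $\Sigma(G,X)$ omits at most one integer $d\ge3$. If it omits $d$, then $X$ is listed for $d$.*

*Proof.* **Type A.** We may take $G=\operatorname{PGL}_N$ and, by duality, $X=\operatorname{Gr}(r,N)$ with $r\le N/2$. Write $N=sr+e$ with $0\le e<r$, so that $s\ge2$. Counting dimensions gives
$$t<\frac{N^2}{r(N-r)}=\frac Nr+\frac N{N-r}\le\frac Nr+2.$$
By Lemma 4.1, $\Sigma(G,X)$ contains every $m\ge s+2$ if $e=0$, and every $m\ge s+3$ if $e>0$.

Now let $m\ge3$ and $(m-1)r<N$. Let $Z$ consist of the $m$-tuples of subspaces contained in a common subspace of dimension $(m-1)r$. It is closed and irreducible, being the image of a bundle over $\operatorname{Gr}((m-1)r,N)$ whose fibre is a product of Grassmannians. It is invariant and maps onto each $X^{m-1}$. It is proper, because $m$ general subspaces span a space of dimension $\min(mr,N)>(m-1)r$. So $Z$ is a circuit. This covers $m\le s$ if $e=0$, and $m\le s+1$ if $e>0$.

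If $e=0$, only $d=s+1$ can be omitted, and $X$ is listed for this $d$. If $e>0$, it remains to find an $(s+2)$-circuit. We use the following claim, which also holds for $e=0$.

*Claim. The tuples $(U_1,\dots,U_{s+1})\in X^{s+1}$ that span $C^N$, and in which any $s$ members have direct sum, form a single orbit.*

For such a tuple, the kernel $K$ of $\bigoplus U_i\to C^N$ has dimension $r-e$, and each projection $K\to U_i$ is injective. Given a second such tuple, choose an isomorphism $K\to\tilde K$ and extend it to isomorphisms $U_i\to\tilde U_i$. These induce an automorphism of $C^N$ carrying the first tuple to the second. This proves the claim. A general tuple satisfies the conditions, so the orbit is $O_{s+1}$.

Assume $e>0$. Fix lines $\ell'_1,\dots,\ell'_{s+2}$ in $C^{s+1}$, any $s+1$ of which span. For lines $\ell_1,\dots,\ell_{s+2}$ in $C^s$, any $s$ of which span, put
$$U_i=\ell_i^{\oplus(r-e)}\oplus(\ell_i')^{\oplus e}\ \subset\ (C^s)^{\oplus(r-e)}\oplus(C^{s+1})^{\oplus e}=C^N.$$
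Each $U_i$ has dimension $r$. By the claim, $(U_1,\dots,U_{s+2})$ is admissible.

Regard a vector space with $s+2$ subspaces as a representation of a quiver. By the Krull–Schmidt theorem, the isomorphism class of $(C^N;U_i)$ determines that of $(C^s;\ell_i)$. There are infinitely many classes of the latter kind, since
$$(s+2)(s-1)>s^2-1=\dim\operatorname{PGL}_s.$$
So the admissible points do not form a single orbit. By Lemma 4.1(2), $s+2\in\Sigma(G,X)$.

**Other types.** We use Popov's computation of $t$ [Po, Theorem 3], with Bourbaki's numbering of the maximal parabolic subgroups $P_i$. Outside type A, one has $t=2$, with the following exceptions:

* $t=3$ for $B_l$ and $C_l$ with $i=1,l$, for $D_l$ with $i=1,l-1,l$, and for $E_7$ with $i=7$;
* $t=4$ for $E_6$ with $i=1,6$.

If $t=2$, then $\Sigma(G,X)$ is full by Lemma 4.1.

If $t=3$, only $3$ can be omitted. The varieties in question are quadrics, Lagrangian Grassmannians, $E_7/P_7$, the spaces $C_l/P_1=\mathbb P^{2l-1}$ with $l\ge2$, and the spinor varieties $\mathbb S_l$ with $l\ge4$. On $\mathbb S_l$ the group is the image of $\operatorname{SO}_{2l}$ or of its subgroup $\operatorname{SO}_{2l-1}$.

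Since $\operatorname{LG}(2,4)=Q^3$ and $\mathbb S_4=Q^6$, all these varieties are listed for $d=3$, except for $\mathbb P^{2l-1}$ and for $\mathbb S_l$ with $l$ odd. In $\mathbb P^{2l-1}$, the collinear triples form a $3$-circuit.

For $l$ odd, let $Z\subset\mathbb S_l^3$ consist of the triples of subspaces containing a common line. It is invariant, and it is the image of a bundle over $Q^{2l-2}$ with fibre $\mathbb S_{l-1}^3$. So it is closed and irreducible, and
$$\dim Z\le 2l-2+3\binom{l-1}2<3\binom l2=\dim\mathbb S_l^3.$$
Any $U,U'\in\mathbb S_l$ satisfy $\dim(U\cap U')\equiv l\pmod 2$, so they share a line. Thus $Z$ maps onto each $\mathbb S_l^2$ and is a $3$-circuit.

Finally, let $t=4$. The two cases are exchanged by an automorphism of $E_6$. Here $X$ is the Cayley plane in $\mathbb P(V)$, where $\dim V=27$. It is listed for $d=4$, so we need only find a $3$-circuit.

Let $\Phi$ be the symmetric trilinear form on $V$ invariant under the simply connected group $E_6$. Its zero set $Z\subset X^3$ is a divisor of class $(1,1,1)$ in $\operatorname{Pic}(X^3)=\mathbb Z^3$. Every hyperplane meets $X$, so $Z$ maps onto each $X^2$.

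It remains to check that $Z$ is irreducible. Each component is invariant and has a nonzero class $(\epsilon_1,\epsilon_2,\epsilon_3)$ with $\epsilon_i\in\{0,1\}$. As $E_6$ has no nontrivial characters, the section defining the component is invariant. The centre $\mu_3$ acts on this section with weight $-(\epsilon_1+\epsilon_2+\epsilon_3)$. So all $\epsilon_i$ equal $1$, and there is only one component. ∎

## 5. Proofs of the main results

Combining Proposition 3.3, Lemmas 3.1, 3.4 and 4.2, and Proposition 4.3 gives the following.

**Proposition 5.1.** *If $p=\operatorname{tp}(a/k)$ satisfies $(\dagger)$, then $\Sigma(p)$ omits at most one integer $d\ge3$. If it omits $d$, then $\dim a<\infty$ and $a$ has a Riccati factor on a variety listed for $d$.*

*Proof.* Suppose $\Sigma(p)$ is not full. By Proposition 3.3, $p$ is finite-dimensional and has a factor $q$ modelled on some $(G,X)$. By Lemma 3.4(2), we may replace $X$ by the quotient given by Lemma 4.2. Now
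$$\Sigma(G,X)=\Sigma(q)\subseteq\Sigma(p),$$
so $\Sigma(G,X)$ is not full. Hence we may take $G$ simple with maximal parabolic stabilisers, and Proposition 4.3 applies. ∎

**Proof of Theorem 1.** If no element of $Y$ belongs to any circuit of length at least $3$, then (a) holds.

Otherwise, let $a\in Y$ be any element belonging to such a circuit, and put $p=\operatorname{tp}(a/k)$. By Proposition 3.2, $p$ satisfies $(\dagger)$. Since $\Sigma(p)\subseteq\Sigma(Y)$, Proposition 5.1 shows that $\Sigma(Y)$ omits at most one integer $d\ge3$.

If $\Sigma(Y)$ omits $d$, then so does $\Sigma(p)$. So $\dim a<\infty$, and $a$ has a Riccati factor on some $X$ listed for $d$. By Lemma 3.4 and the table, $\dim a\ge\dim X\ge d-2$.

The binding group of a Riccati factor is linear and noncommutative. By (F6), this is impossible if $\delta=0$ on $k$. The examples are constructed in Section 6. ∎

**Proof of Corollary 2.** A dependent $h$-wise independent family contains a circuit of length at least $h+1\ge3$. By Theorem 1, $\Sigma(Y)$ contains $h+1$, except in case (c) with $d=h+1$, when it contains $h+2$.

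Circuits of these lengths are dependent and $h$-wise independent. A circuit of length $h+1$ can be enlarged to such a family with $h+2$ members by adding a conjugate of one of its members that is independent from the circuit.

Optimality follows from the examples of case (c) with $d=h+1$. ∎

**Proof of Corollary 3.** If $\Sigma(Y)=\emptyset$, any number of distinct elements are independent. Otherwise we are in case (c). Some $a\in Y$, of type $p$, then has a factor $q$ modelled on $(G,X)$, with $G$ simple and $X$ listed for $d$.

The $k$-definable surjection $p(\mathcal U)\to q(\mathcal U)$ is injective, since two realisations with the same image are dependent. So $p$ itself is modelled on $(G,X)$. By Lemma 3.4, $\dim X=n$ and the action is $2$-transitive.

By Knop's theorem [Kn, Satz 2], the only faithful $2$-transitive actions of connected reductive groups are those of projective linear groups on projective spaces. So the action is that of $\operatorname{PGL}_{n+1}$ on $\mathbb P^n$. This variety is listed only for $d=n+2$. ∎

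**Proof of Theorem 4.** If $k\langle a_1,a_2\rangle$ has a new constant, then $p$ is nonorthogonal to $\mathcal C$. By Proposition 5.1, $\Sigma(p)$ is nonempty. By Theorem 1 it is full.

If there is no new constant, then $k\langle a_1,a_2\rangle$ is linearly disjoint from $\mathcal C$ over $k$. By (F6), $p$ is orthogonal to $\mathcal C$. Since $k\subset\mathcal C$, no abelian variety over $k$ has a Manin kernel in the sense of (F2). So $(\dagger)$ fails, and $\Sigma(p)=\emptyset$ by Proposition 3.2.

For the last assertion, regard each $\gamma_i$ as a point of $V$ in the differential field of meromorphic functions on the disc. By the density hypothesis, these points are pairwise independent realisations of the generic type $p$ of the vector field over $\mathbb C$. They generate no new constants. Hence $\Sigma(p)=\emptyset$, and the points are independent. This is the required Zariski density. ∎

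## 6. Every entry of the table occurs

We now work over $\mathbb C$. The transitivity statements in the next proof are classical, and we include the arguments for completeness.

**Proposition 6.1.** *If $X$ is listed for $d$ and $G=\operatorname{Aut}^\circ(X)$, then $\Sigma(G,X)=\{3,4,\dots\}\setminus\{d\}$.*

*Proof.* By Proposition 4.3 and Lemma 4.1(2), it suffices to show that $O_{d-1}$ exists and that every admissible point of $X^d$ has an open orbit.

*Grassmannians.* Here $N=sr$ and $d=s+1$. The orbit $O_s$ consists of the direct sum decompositions of $\mathbb C^N$. The claim in the proof of Proposition 4.3, with $e=0$, says that the admissible points form one orbit.

*The other entries with $d=3$.* In each case the parabolic subgroup has commutative unipotent radical and is conjugate to its opposite. So $O_2$ consists of the pairs with opposite stabilisers.

Take an admissible triple. Let $\mathfrak p_i$ be the Lie algebras of the three stabilisers, and $\mathfrak n_i$ their nilradicals. There is a grading
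$$\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1,\qquad \mathfrak g_1=\mathfrak n_1,\quad \mathfrak g_{-1}=\mathfrak n_2.$$
Both $\mathfrak p_2$ and $\mathfrak p_3$ are opposite to $\mathfrak p_1$, so $\mathfrak n_3=e^{\operatorname{ad}u}\mathfrak n_2$ for some $u\in\mathfrak g_1$. Thus every $w\in\mathfrak n_3$ has the form
$$w=v+[u,v]+\tfrac12[u,[u,v]],\qquad v\in\mathfrak g_{-1}.$$
If $w\in\mathfrak n_1+\mathfrak n_2$, its degree zero part $[u,v]$ vanishes. Then $w=v\in\mathfrak n_2\cap\mathfrak n_3=0$.

So the sum map $\bigoplus\mathfrak n_i\to\mathfrak g$ is injective. Its transpose under the Killing form is the map $\mathfrak g\to\bigoplus\mathfrak g/\mathfrak p_i$, which is therefore surjective. Hence the orbit of the triple is open.

*The Cayley plane.* We use the standard model; see [SV] for background. The space $V$ consists of the Hermitian $3\times3$ matrices over the complex octonions. Write $\xi_i$ for the diagonal entries, $u_i$ for the off-diagonal entries, and $\nu$ for the octonion norm. Then $X\subset\mathbb P(V)$ is defined by
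$$\nu(u_i)=\xi_j\xi_l,\qquad \xi_i\bar u_i=u_ju_l,$$
where $(i,j,l)$ runs over the cyclic permutations of $(1,2,3)$.

Let $e_1,e_2,e_3$ be the diagonal idempotents. The stabiliser of $([e_1],[e_2],[e_3])$ in the simply connected group $E_6$ is $T\cdot\operatorname{Spin}_8$. Here $T$ is the two-dimensional torus acting by $x\mapsto DxD$, with $D$ diagonal of determinant one. The orbit has dimension $78-30=48$, so it is $O_3$.

The value $\Phi(e_j,e_l,x)$ is a fixed nonzero multiple of the entry $\xi_i$ of $x$. In particular, $\Phi$ does not vanish on $O_3$. So an admissible quadruple can be moved to $([e_1],[e_2],[e_3],[x])$ with all $\xi_i\neq0$. Using $T$ and rescaling $x$, we make all $\xi_i$ equal to $1$. Then $x$ is determined by the pair $(u_1,u_2)$ of octonions of norm one.

The group $\operatorname{Spin}_8$ acts on $u_1$ and $u_2$ through two inequivalent eight-dimensional representations. It is transitive on the first unit sphere, with stabiliser $\operatorname{Spin}_7$. This stabiliser acts on $u_2$ by its spin representation, and is transitive on the second unit sphere. Hence the admissible quadruples form one orbit. ∎

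It remains to realise these spaces by differential equations. Let $(d,X)$ be an entry of the table, $G=\operatorname{Aut}^\circ(X)$, and $k=\mathbb C(z)^{\rm alg}$.

Every connected linear algebraic group is the Galois group of a Picard–Vessiot extension of $\mathbb C(z)$ [MS]. Since $G$ is connected, the Galois group is unchanged over $k$. Every $G$-torsor over $k$ is trivial. So the extension has the form $k(g)$, where $g\in G(\hat k)$ is generic in $G$ over $k$ and $A=\delta(g)g^{-1}$ lies in $\mathfrak g(k)$. The group $\Gamma$ acts by $g\mapsto gc$, and every $c\in G(\mathcal C)$ occurs.

The infinitesimal action of $A$ on $X$ defines the Riccati system
$$\delta y=A\cdot y .$$
Its solution set is $Y=g\cdot X(\mathcal C)$. This set is $k$-definable, and $\Gamma$ is transitive on it, so it is the set of realisations of a single type. The map $y\mapsto g^{-1}y$ shows that this type is modelled on $(G,X)$.

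All points of $Y$ are Zariski generic in $X$ over $k$, so they lie in a fixed open Bruhat cell. Thus $Y$ is the solution set of a first order system in $\dim X$ unknowns. By Lemma 3.4 and Proposition 6.1,
$$\Sigma(Y)=\{3,4,\dots\}\setminus\{d\}.$$
This completes the proof of Theorem 1. ∎
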